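# Stably free modules over surface groups, and unbounded non-cancellation for 2-complexes and 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the fundamental group of a closed hyperbolic surface. We construct indecomposable stably free modules of arbitrarily large rank over $\mathbb ZG$, and over $kG$ for every field $k$. This answers Serre's problem for surface groups negatively. The integral modules are second homotopy groups of explicit finite 2-complexes. For orientable surfaces, the same method shows that cancellation of $S^2\times S^2$ fails at arbitrarily large Euler characteristic among closed smooth 4-manifolds with fundamental group $G$.

## 1. Introduction

Throughout, $\Sigma$ is a closed connected surface with $\chi(\Sigma)<0$, orientable or not, and $G=\pi_1\Sigma$. Modules are left modules. An $R$-module $P$ is *stably free of rank $m$* if $P\oplus R^j\cong R^{m+j}$ for some $j$. We consider two questions.

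1. Is every finitely generated projective module over $\mathbb ZG$, or over $kG$ for a field $k$, free?
2. Is every finite 2-complex with fundamental group $G$ *standard*, that is, homotopy equivalent to some $\Sigma\vee mS^2$?

### Previous results

The analogous questions have positive answers for free groups (Bass [Ba], Wall [Wa]) and for the torus (Quillen–Suslin, see [Sw]). For the Klein bottle, Artamonov [Ar] found non-free stably free modules of rank one, and Mannan [Ma] found a non-standard 2-complex.

For hyperbolic surfaces the known results were partial and positive. Avramidi [Av] proved that complexes with two 2-cells are standard when the genus is very large. Avramidi and Delzant [AD] extended this to presentations with any fixed number of relators, when the genus is large in terms of that number. Henneke and López-Álvarez [HL] proved that finitely generated projective $kG$-modules are stably free, and that $kG$ is a Sylvester domain exactly when they are free. Question 2, in terms of $\pi_2$, is raised in [Ma, §1].

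For general groups, Nicholson [Ni] constructed the first non-free stably free modules of each rank $m\ge2$ over integral group rings, and corresponding 2-complexes. His group is a free product of $m$ trefoil groups, so it depends on $m$. His example of one group with unbounded ranks is not finitely generated.

Stably diffeomorphic 4-manifolds with equal Euler characteristic need not be homotopy equivalent (Kreck–Schafer [KS]; see [HN] for recent work on such families). For finite fundamental groups they are homeomorphic once one of them has an $S^2\times S^2$ summand (Hambleton–Kreck [HK]). Nicholson [Ni, §1.4] records as open whether cancellation can fail, for any group, above the minimal Euler characteristic of a stable class. He attributes the smooth version of the question to Kreck and Crowley.

### New results

**Theorem A.** *Let $n\ge3$, with $n\ge6$ if $\chi(\Sigma)=-1$, and put $m=n|\chi(\Sigma)|+1$. There is a finite 2-complex $X$ with $\pi_1X=G$ such that:*

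1. *$X\vee S^2\simeq\Sigma\vee(m+1)S^2$. Hence $\pi_2X\oplus\mathbb ZG\cong(\mathbb ZG)^{m+1}$.*
2. *If $k$ is $\mathbb Z$ or a field, every nonzero $kG$-homomorphism $k\otimes\pi_2X\to kG$ is injective. The stably free module $k\otimes\pi_2X$ is indecomposable and not free.*
3. *$X$ is not homotopy equivalent to $Y\vee S^2$ for any complex $Y$.*

Thus both questions have negative answers for every $\Sigma$, and $kG$ is never a Sylvester domain. Together with [Ma], this shows that the torus is the only closed aspherical surface whose group has only standard finite 2-complexes. The single group $\langle a,b,c\mid[a,b]c^2\rangle$ has examples of every rank $m\ge7$.

In genus two, the first example is given by the following presentation, where $[a,b]=aba^{-1}b^{-1}$ and $t_i=c^{i-1}tc^{1-i}$:

$$\left\langle a,b,c,d,t\ \middle|\ \begin{array}{l}[a,b][c,d],\quad [c^3,t],\quad[d,t],\\ at_1a^{-1}=t_1t_2,\quad[a,t_2],\quad[a,t_3],\\ {}[b,t_1],\quad bt_2b^{-1}=t_2t_3,\quad[b,t_3]\end{array}\right\rangle .$$

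Its $\pi_2$ is indecomposable of rank $7$.

**Theorem B.** *Suppose $\Sigma$ is orientable. There is a closed oriented smooth 4-manifold $M_0$ with fundamental group $G$, and for arbitrarily large $l$ another such manifold $M$, such that:*

1. *$M\#j(S^2\times S^2)$ is diffeomorphic to $M_0\#(l+j)(S^2\times S^2)$ for some $j$;*
2. *$M$ is not homotopy equivalent to $N\#(S^2\times S^2)$ for any closed 4-manifold $N$.*

In the terminology of [Ni], cancellation for 4-manifolds with this fundamental group fails at every level, both up to homeomorphism and up to diffeomorphism.

### Method

The strategy resembles Bergman's analysis of Cedó's monoid [Be, §§5–6]. He controls cancellation in a product by applying automorphisms of a free group that fix the commutator $z$, and by examining extreme terms for a real-valued degree. He also suggests working with convex hulls of supports.

Here $z$ is the surface relator, the automorphisms are replaced by a continuous family of point-pushing maps, and the degree is hyperbolic distance. After point-pushing, an extreme term of an equivariant intersection product comes from a single crossing, so it cannot cancel (Theorem 3.2).

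The choice of the extreme term follows the unique-product arguments of Delzant [De] and Bowditch [Bo]. Non-cancellation in a twisted intersection pairing also underlies Bigelow's work [Bi]. Our rank-one condition on $z-1$ is suggested by the Calogero–Moser description of ideals of the Weyl algebra [BW].

## 2. Hyperbolic geometry and point-pushing

**Lemma 2.1** (cf. [Bo]). *There is a hyperbolic structure $\Sigma=G\backslash\mathbb H$ such that, for all $p,p'\in\mathbb H$ and $1\ne t\in G$,*
$$\max\{\operatorname{dist}(p,tp'),\operatorname{dist}(p,t^{-1}p')\}>\operatorname{dist}(p,p').$$

*Proof.* Let $t$ have translation length $\ell>0$. Let $\eta,\eta'$ be the signed distances of $p,p'$ from its axis, and let $s$ be the distance between their projections to the axis. Put
$$C=\cosh\eta\cosh\eta'\cosh s,\qquad B=\sinh\eta\sinh\eta'.$$
Then $|B|<C$ and $\cosh\operatorname{dist}(p,p')=C-B$. The mean of the two numbers $\cosh\operatorname{dist}(p,t^{\pm1}p')$ is $C\cosh\ell-B$ if $t$ preserves orientation, and $C\cosh\ell+B$ otherwise. So the inequality holds if $t$ preserves orientation or $\cosh\ell\ge3$. In particular, any hyperbolic structure works when $\Sigma$ is orientable.

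A non-orientable $\Sigma$ is obtained from an orientable surface by identifying antipodal points on each of its one or two boundary circles. Build that orientable surface from pairs of pants whose cuffs all have length $2\ell_0$, where $\cosh\ell_0=3$. By the hexagon and pentagon formulas, the distance $\ell_1$ between two cuffs and the distance $\ell_2$ from a cuff to the opposite seam satisfy
$$\cosh\ell_1=\frac{\cosh\ell_0}{\cosh\ell_0-1}=\frac32,\qquad \cosh\ell_2=\sinh\ell_0\sinh\ell_1=\sqrt{10}.$$
Hence $2\ell_1>\ell_0$ and $\ell_2>\ell_0$.

An orientation-reversing closed geodesic either runs along the image of a boundary circle, and has length at least $\ell_0$, or crosses such an image. In the second case, cut it along all cuffs. An arc from a cuff to itself crosses the opposite seam, so it is longer than $\ell_0$. If there is no such arc, there are at least two arcs, each of length at least $\ell_1$. In all cases $\ell\ge\ell_0$. ∎

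Fix this structure and a point $o\in\mathbb H$. Put $O=Go$ and $U=\mathbb H\setminus O$.

**Lemma 2.2.** *There are diffeomorphisms $\tau_{p,p'}$ of $\mathbb H$, depending smoothly on $p,p'\in\mathbb H$ and commuting with $G$, such that*
$$\tau_{p,p}=\mathrm{id},\qquad\tau_{p,p'}(p)=p',\qquad\operatorname{dist}(\zeta,\tau_{p,p'}\zeta)\le\operatorname{dist}(p,p')\quad(\zeta\in\mathbb H).$$

*Proof.* Fix a radius smaller than the injectivity radius of $\Sigma$. Extend a vector $\xi\in T_p\mathbb H$ by radial parallel transport. Multiply by a fixed radial bump function with values in $[0,1]$, equal to $1$ near $p$ and supported within that radius. The sum of the $G$-translates is an invariant vector field $\hat\xi$, depending smoothly on $(p,\xi)$, with $\hat\xi(p)=\xi$ and $|\hat\xi|\le|\xi|$ everywhere.

Let $\gamma:[0,1]\to\mathbb H$ be the geodesic from $p$ to $p'$. Define $\tau_{p,p'}$ as the time-one flow of the time-dependent field $\widehat{\dot\gamma(t)}$. ∎

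Put
$$\sigma(p,p')=\tau_{p,p'}(o),\qquad\psi(p)=\sigma(p,o).$$

**Lemma 2.3.**

1. *$\operatorname{dist}(o,\sigma(p,p'))\le\operatorname{dist}(p,p')$, and $\sigma(ho,p')=h^{-1}p'$ for $h\in G$.*
2. *At each point $(ho,p')$, both partial differentials of $\sigma$ are invertible. In particular $\psi$ is a local diffeomorphism at $ho$, and $\psi(ho)=h^{-1}o$.*
3. *$\psi$ restricts to a homotopy equivalence $U\to U$.*

*Proof.* Part 1 follows from Lemma 2.2. It also shows that $\partial_{p'}\sigma$ is invertible at $(ho,p')$. Differentiating $\tau_{p,p'}(h^{-1}p)=h^{-1}p'$ in $p$ at $p=ho$ gives
$$\partial_p\sigma=-d\tau_{ho,p'}\circ dh^{-1},$$
which is invertible. This proves part 2.

Let $\Omega=\{(\zeta,p)\in\mathbb H\times\mathbb H:\zeta\notin Gp\}$ and $\rho(\zeta,p)=\tau_{p,o}(\zeta)$. The map $(\zeta,p)\mapsto(\rho(\zeta,p),p)$ is a diffeomorphism $\Omega\to U\times\mathbb H$. Thus $\rho:\Omega\to U$ is a homotopy equivalence, and so is its section $\zeta\mapsto(\zeta,o)$. Interchanging coordinates preserves $\Omega$, so $p\mapsto(o,p)$ is also a homotopy equivalence $U\to\Omega$. Its composite with $\rho$ is $\psi$. ∎

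## 3. A non-vanishing theorem

Local systems have finite-dimensional fibres over a field $k$. A class in $H_1(U;\mathcal L)$ is *peripheral* if it is a sum of classes carried by small punctured discs about points of $O$.

**Lemma 3.1.** *Let $x\in H_1(U;\mathcal L)$ be non-peripheral. There is a set $K$, the convex hull of finitely many and at least two points of $O$, with the following property. For each extreme point $u$ of $K$ there are a geodesic segment $e\subset K$ starting at $u$ and an open disc $B_u$ centred at $u$ such that, for all small $\varepsilon>0$, the class $x$ is represented modulo peripheral classes by a cycle which:*

* *lies in the closed $\varepsilon$-neighbourhood $N_\varepsilon K$;*
* *consists, inside $B_u$, of the circle of radius $\varepsilon$ about $u$, based on $e$, and the part of $e$ outside that circle;*
* *has a coefficient $v$ on the circle and the coefficient $\pm(\mu-1)v\ne0$ on $e$, where $\mu$ is the monodromy of the circle.*

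*Proof.* Consider finite sets $A=O\cap\operatorname{conv}A$ such that, modulo peripheral classes, $x$ is carried by $U\cap N_\varepsilon(\operatorname{conv}A)$ for small $\varepsilon$. This condition does not depend on the small number $\varepsilon$. Such sets exist because, by cocompactness, every compact set lies in the convex hull of finitely many points of $O$. Choose $A$ minimal and put $K=\operatorname{conv}A$. Since $x$ is not peripheral, $|A|\ge2$.

Let $u$ be an extreme point, and put $K_0=\operatorname{conv}(A\setminus\{u\})$. Then $O\cap K_0=A\setminus\{u\}$. Let $e$ be the shortest segment from $u$ to $K_0$, and let $B_u$ have radius half its length.

Form the union of $U\cap N_\varepsilon K_0$, the circle of radius $\varepsilon$ about $u$, and the part of $e$ joining them. Its inclusion into the punctured disc $U\cap N_\varepsilon K$ is a homotopy equivalence. So we obtain a cycle with the first two properties. If $v$ is its coefficient on the circle, the cycle condition at the base point makes its coefficient on $e$ equal to $\pm(\mu-1)v$. If this vanished, the circle would be a peripheral cycle and the rest would lie in $N_\varepsilon K_0$, contradicting minimality. ∎

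Orient $\mathbb H$. For $x\in H_1(U;L)$ and $y\in H_1(U;L^*)$, the intersection number $x\cdot y\in k$ is, up to a fixed sign, the intersection number of
$$x\times y\in H_2(U\times U;L\boxtimes L^*)$$
with the diagonal $\Delta$, coefficients being paired by evaluation. It can be computed from any representing 2-cycle transverse to $\Delta$. It vanishes if $x$ or $y$ is peripheral, since a peripheral cycle can be shrunk away from any compact subset of $U$.

**Theorem 3.2.** *Let $L$ be a $G$-equivariant local system on $U$ whose monodromy $\mu$ about a puncture satisfies $\operatorname{rank}(\mu-1)=1$. If $x\in H_1(U;L)$ and $y\in H_1(U;L^*)$ are non-peripheral, then $x\cdot gy\ne0$ for some $g\in G$.*

*Proof.* By Lemma 2.3, we can write $x=\psi_*x'$ and $y=\psi_*y'$, with $x'\in H_1(U;\psi^*L)$ and $y'\in H_1(U;\psi^*L^*)$. The map $\psi_*$ sends peripheral classes to peripheral classes. Hence $x',y'$ are non-peripheral, and changing them by peripheral classes does not change any $x\cdot gy$. Let $K,K'$ be the convex sets that Lemma 3.1 gives for $x',y'$.

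*Step 1: the choice of $g$.* Let $D>0$ be the maximum of the distance on $K\times K'$. Balls are strictly convex, so this maximum is attained only at pairs of extreme points. Choose such a pair $(u,u')=(ho,h'o)$, and put
$$g=h^{-1}h',\qquad Z=\{(p,p')\in\mathbb H\times\mathbb H:\sigma(p,p')=go\}.$$
We claim that
$$Z\cap(K\times K')=\{(u,u')\}.\tag{1}$$

Lemma 2.3(1) shows that $(u,u')\in Z$. It also shows that any $(p,p')$ in the intersection has $\operatorname{dist}(p,p')\ge\operatorname{dist}(o,go)=D$. So $p=h_1o$ and $p'=h_1'o$ are extreme points, and $h_1^{-1}h_1'=g$. With $t=h_1h^{-1}$ we get $p=tu$ and $p'=tu'$. Then
$$\operatorname{dist}(u,tu')\le D,\qquad\operatorname{dist}(u,t^{-1}u')=\operatorname{dist}(tu,u')\le D.$$
Lemma 2.1 forces $t=1$, proving (1).

*Step 2: deforming the product cycle.* Define
$$\Theta(p,p')=\tau_{p',o}\bigl(\sigma(p,p')\bigr).$$
If $p\in U$, then $o\notin Gp$, so $\sigma(p,p')\notin Gp'$ and $\Theta(p,p')\in U$. This holds for every $p'\in\mathbb H$. Moreover $\Theta(p,o)=\psi(p)$.

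Let $p'_s$, $0\le s\le1$, be the geodesic from $o$ to $p'$. Then
$$f_s(p,p')=\bigl(\Theta(p,p'_s),\,g\psi(p')\bigr)$$
is a homotopy of maps $U\times U\to U\times U$, with
$$f_0=\psi\times g\psi,\qquad f_1(p,p')=\bigl(\tau_{p',o}(\sigma(p,p')),\ \tau_{p',o}(go)\bigr).$$
Transporting coefficients along the homotopy, we obtain
$$(f_1)_*(x'\times y')=x\times gy,\qquad f_1^{-1}(\Delta)=Z\cap(U\times U).$$
The map $f_1$ is transverse to $\Delta$ wherever $\sigma$ is a submersion.

*Step 3: there is exactly one intersection point.* Apply Lemma 3.1 at $u$ and $u'$, obtaining segments $e,e'$ and cycles with parameters $\varepsilon,\varepsilon'$.

By Lemma 2.3(2), there are arbitrarily small open neighbourhoods $B\subset B_u$ of $u$ and $B'\subset B_{u'}$ of $u'$ such that $\sigma$ is a submersion on $B\times B'$, and $Z\cap(B\times B')$ is the graph of a diffeomorphism $\varphi:B\to B'$. By (1) and compactness,
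$$Z\cap(N_\varepsilon K\times N_{\varepsilon'}K')\subset B\times B'$$
for all small $\varepsilon,\varepsilon'$. So the intersections with $\Delta$ correspond to intersections, in $B'$, of the second cycle with the $\varphi$-image of the first.

By (1), the smooth arc $\varphi(e\cap B)$ meets $e'$ only at its initial point $u'$. For small $\varepsilon'$ it crosses the circle of radius $\varepsilon'$ about $u'$ exactly once, transversely, and away from the base point. Fix such an $\varepsilon'$. Then choose $\varepsilon$ so small that $\varphi$ maps the closed $\varepsilon$-disc about $u$ strictly inside that circle.

There is now exactly one intersection point $(p,p')$, and it is transverse. The point $p$ lies on $e$, and $p'$ lies on the circle about $u'$.

*Step 4: its contribution is nonzero.* Put $q=h^{-1}o$. Then $g\psi(u')=q$, and $\Theta(u,\zeta)=q$ for all $\zeta$. Let $W$ be a disc about $q$ containing no other point of $O$. We may assume that $B,B'$ were chosen so small that both coordinates of $f_s$ lie in $W$ on $B\times B'$, for all $s$.

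On $W\setminus\{q\}$, the image of $\mu-1$ is a rank-one sub-local system $\Lambda\subset L$. A covector is $\mu$-invariant exactly when it annihilates $\Lambda$. Since $\psi$ and $g\psi$ are local diffeomorphisms at $u$ and $u'$, the local monodromies there correspond to $\mu^{\pm1}$.

By Lemma 3.1, the coefficient of the first cycle at $p$ is a nonzero vector of $\Lambda$. It remains so when transported along the homotopy, whose track stays in $W\setminus\{q\}$. The coefficient of the second cycle at $p'$ is a non-invariant covector. Because $\Lambda$ has rank one, these two coefficients have nonzero pairing. Hence $x\cdot gy\ne0$. ∎

## 4. The modules

Give $\Sigma$ a cell structure with one vertex, $r=2-\chi(\Sigma)$ edges and one face, with the image of $o$ inside the face. Then $G=F/\langle\!\langle z\rangle\!\rangle$, where $F$ is free on the set $\mathcal S$ of edges and $z$ is the boundary word. The space $U$ deformation retracts equivariantly onto the Cayley graph of $G$. Put $R=kG$.

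A $kF$-module $V$ of finite dimension $n$ defines an equivariant local system $L$ on $U$. Its fibre at each vertex is $V$, and transport along the edge from $g$ to $gs$ is $v\mapsto s^{-1}v$. The groups $H_*(U;L)$ are computed by
$$C_1=\bigoplus_{s\in\mathcal S}R\otimes V\xrightarrow{\ \partial\ }C_0=R\otimes V,\qquad\partial(g\otimes v)_s=gs\otimes v-g\otimes sv.\tag{2}$$
Here $R$ acts on the first tensor factor. Define
$$P_V=H_1(U;L)/\{\text{peripheral classes}\}.$$

Call $V$ *admissible* if $z-1$ has rank one on $V$, and neither $V$ nor $V^*$ has a nonzero quotient module on which $z$ acts trivially. The second condition says that $H_0(U;L)=H_0(U;L^*)=0$. It follows from the first when $V$ is irreducible.

**Theorem 4.1.** *If $V$ is admissible, then $P_V$ is stably free of rank $n|\chi(\Sigma)|+1$, and every nonzero homomorphism $P_V\to R$ is injective. Consequently $P_V$ is indecomposable and admits no surjection onto $R$.*

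*Proof.* The map (2) is onto, hence split. So $H_1(U;L)\oplus R^n\cong R^{rn}$.

Let $U_0\simeq U$ be the complement of a $G$-invariant family of small open discs about $O$. Its boundary circles are permuted freely and transitively, so $H_1(\partial U_0;L)\cong R\otimes V^z\cong R^{n-1}$. The image of this module in $H_1(U;L)$ is the peripheral submodule.

Consider the exact sequence
$$H^1_c(U_0,\partial U_0;L^*)\to H^1_c(U_0;L^*)\to H^1_c(\partial U_0;L^*)\to H^2_c(U_0,\partial U_0;L^*).$$
By Poincaré duality, its outer terms are $H_1(U;L^*)$ and $H_0(U;L^*)=0$.

Taking the coefficient of $1\in G$ identifies $R$-valued $R$-linear functionals on cellular chains with compactly supported cochains. The two middle terms are therefore the $R$-duals of the corresponding groups $H_1$. For $U_0$ this uses that (2) splits; for $\partial U_0$ it holds circle by circle. The sequence becomes
$$H_1(U;L^*)\to\operatorname{Hom}_R(H_1(U;L),R)\to\operatorname{Hom}_R(H_1(\partial U_0;L),R)\to0.\tag{3}$$

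Surjectivity on the right shows that the free module $H_1(\partial U_0;L)$ embeds in $H_1(U;L)$ as a direct summand. Hence $P_V\oplus R^{2n-1}\cong R^{rn}$, which gives the stated rank.

Let $\lambda:P_V\to R$ be nonzero. By (3), there is $y\in H_1(U;L^*)$ such that the coefficient of $g$ in $\lambda(x)$ is $\pm\,x\cdot gy$, for all $x$ and $g$. The class $y$ is non-peripheral because $\lambda\ne0$. Theorem 3.2 now shows that $\lambda$ is injective.

Suppose $P_V=P_1\oplus P_2$ with $P_1\ne0$. Being projective, $P_1$ has a nonzero functional. Its extension by zero is injective, so $P_2=0$. Finally, a surjection $P_V\to R$ would be an isomorphism. This is impossible because $\dim_k(k\otimes_RP_V)=n|\chi(\Sigma)|+1\ge2$. ∎

## 5. Proof of Theorem A

### An action on a free group

Write $\Sigma=T^2\#\Sigma'$. We may take $z=[a,b]z'$, where $z'$ is the boundary word for $\Sigma'$ and does not involve $a,b$.

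Choose a transitive action of $G$ on $\{1,\dots,n\}$ in which $a$ and $b$ fix $1,2,3$. If $\chi(\Sigma)\le-2$, use a surjection $G\to\pi_1\Sigma'\to\mathbb Z/n$. If $\chi(\Sigma)=-1$, then $z=[a,b]c^2$, and we use
$$a\mapsto(4\ 5\ \cdots\ n),\qquad b\mapsto1,\qquad c\mapsto(1\ 4)(2\ 5)(3\ 6).$$

Let $T$ be free on $t_1,\dots,t_n$, and put $\pi_s(t_i)=t_{si}$. Define automorphisms $\alpha:t_1\mapsto t_1t_2$ and $\beta:t_2\mapsto t_2t_3$, each fixing the other generators. Define $\theta:F\to\operatorname{Aut}T$ by
$$\theta_a=\alpha\pi_a,\qquad\theta_b=\beta\pi_b,\qquad\theta_s=\pi_s\quad(s\in\mathcal S\setminus\{a,b\}).$$
Since $\pi_a,\pi_b$ commute with $\alpha,\beta$, we have $\theta_z=[\alpha,\beta]$. Direct computation gives
$$\theta_z(t_1)=t_1t_2t_3^{-1}t_2^{-1},\qquad\theta_z(t_i)=t_i\quad(i\ne1).\tag{4}$$

Call a pair $(s,i)$ *exceptional* if $s\in\{a,b\}$ and $i\le3$, and *ordinary* otherwise. For exceptional pairs $si=i$. For ordinary pairs $\theta_s(t_i)=t_{si}$.

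Let $k$ be a field, and let $V=k\otimes T_{\mathrm{ab}}$, with basis $v_1,\dots,v_n$. By (4), $(z-1)V=kv_3$ and $(z-1)V^*=kv_1^*$. For ordinary pairs, $sv_i=v_{si}$ and $sv_i^*=v_{si}^*$. By transitivity, $v_3$ generates $V$ and $v_1^*$ generates $V^*$. So $V$ is admissible.

Let $X_0$ be the complex of the presentation
$$\langle\,\mathcal S,t_1,\dots,t_n\mid z,\ \ st_is^{-1}=\theta_s(t_i)\ \ (s\in\mathcal S,\ 1\le i\le n)\,\rangle.$$
We label the last $rn$ relators by the pairs $(s,i)$. By (4), the relators imply $t_3=1$. The ordinary relators then give $t_i=1$ for all $i$. Hence $\pi_1X_0=G$.

In the universal cover, the cell $(s,i)$ has boundary $s\otimes v_i-1\otimes sv_i$, where $g\otimes v_i$ denotes the loop $t_i$ at the vertex $g$. Thus $C_*(\widetilde X_0;k)$ is the direct sum of $C_*(\widetilde\Sigma;k)$ and the complex (2) shifted up by one degree. Therefore
$$H_2(\widetilde X_0;k)=H_1(U;L).\tag{5}$$

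### Deleting relators

The permutation action defines a connected $n$-sheeted cover $\widehat\Sigma\to\Sigma$. Its vertices are $1,\dots,n$. It has an edge $(s,i)$ from $si$ to $i$ for each pair, and a face $f_i$ whose boundary reads $z$ starting at $i$. For $i\le3$, the exceptional edges $(a,i),(b,i)$ are loops. Each is traversed twice in the first four steps of $\partial f_i$, so it has $f_i$ on both sides.

Choose a spanning tree in the dual graph, rooted at $f_1$. For $i\ne1$, let $e_i$ be the edge of $\widehat\Sigma$ dual to the tree edge joining $f_i$ to its parent. The set $E=\{e_2,\dots,e_n\}$ consists of ordinary edges. Moreover:

$(*)$ *For $i\ne1$, the path $\partial f_i$ traverses $e_i$ exactly once. Its other edges in $E$ are the $e_j$ for which $f_j$ is a child of $f_i$.*

Let $X\subset X_0$ be obtained by deleting the $n-1$ relators labelled by $E$.

**The fundamental group is unchanged.** Write $z=x_1\cdots x_{2r}$ as a word in $\mathcal S^{\pm1}$. Fix $i\ne1$, and define elements of $T$ by
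$$w_0=t_i,\qquad w_j=\theta_{x_j}^{-1}(w_{j-1}).$$
By (4), $w_{2r}=t_i$. Consider the $2r$ equations
$$x_j^{-1}w_{j-1}x_j=w_j.\tag{6}$$

Exceptional edges occur in $\partial f_i$ only when $i\in\{2,3\}$ and $j\le4$. For those steps, (6) follows from the six exceptional relators, and $w_4=t_i$. At every other step, $w_{j-1}$ and $w_j$ are the generators indexed by the endpoints of the $j$-th edge, and (6) is the relator of that edge.

Since $z=1$ in $\pi_1X$, any one of the equations (6) follows there from the others. By $(*)$ and induction from the leaves of the dual tree, every deleted relator holds in $\pi_1X$. So $\pi_1X=G$.

**The second homotopy module.** Under (5), the peripheral submodule is generated by cycles $y_2,\dots,y_n$. Here $y_i$ is the loop $z$ in the Cayley graph with initial coefficient $v_i$. Its successive coefficients are the images of the $w_j$ in $V$. Thus each ordinary edge $(s,i')$ traversed by $\partial f_i$ contributes to $y_i$ a term $\pm(g\otimes v_{i'})_s$ with $g\in G$. All other terms involve only exceptional pairs.

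By $(*)$, the matrix of $E$-coordinates of $y_2,\dots,y_n$ is triangular in a suitable order, with diagonal entries in $\pm G$. So the projection $H_2(\widetilde X_0;k)\to R^E$ restricts to an isomorphism on the peripheral submodule. The kernel of this projection is $H_2(\widetilde X;k)$. Hence
$$k\otimes\pi_2X=H_2(\widetilde X;k)\cong P_V.\tag{7}$$

**One stabilisation suffices.** Attach a 2-cell to $X$ along the null-homotopic loop $t_3$. The result $X'$ is homotopy equivalent to $X\vee S^2$.

The open faces of $\widehat\Sigma$ and the open edges in $E$ form an open disc. Its complement is therefore a connected graph; choose a spanning tree in it. The tree's edges are not loops, so they are ordinary.

Form the subcomplex of $X'$ consisting of $\Sigma$, the loops $t_i$, the new 2-cell, and the $n-1$ relator cells of this tree. It collapses onto $\Sigma$, working from the leaves towards the vertex $3$. The remaining $rn-2(n-1)=m+1$ cells are attached along loops that are null-homotopic in this subcomplex. So $X'\simeq\Sigma\vee(m+1)S^2$, proving part 1.

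Part 2 follows from (7) and Theorem 4.1 when $k$ is a field. It follows for $k=\mathbb Z$ by tensoring with $\mathbb Q$, since $\pi_2X$ is torsion-free. Part 3 follows because $\pi_2(Y\vee S^2)$ has a free direct summand. ∎

For the presentation in the introduction, take $n=3$, let $c$ act as $(1\ 2\ 3)$ and $a,b,d$ trivially, and take $E=\{(d,2),(d,3)\}$. Then eliminate the generators $t_2,t_3$.

## 6. Proof of Theorem B

Let $\Sigma$ be orientable, with $z=[a,b][c,d]\cdots$. We use Lefschetz fibrations over $\Sigma$ with exactly one singular fibre. Korkmaz and Ozbagci [KO] constructed such fibrations by writing a Dehn twist as a product of two commutators. We adapt their factorisation to control the fundamental group. The facts about Dehn twists that we use are in [FM].

### Construction

Let $\Phi$ be a closed oriented surface of genus $h\ge3$. Choose in it a four-holed sphere with connected complement and boundary curves $c_0,\dots,c_3$. The lantern relation reads
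$$T_{c_0}=(T_{d_1}T_{c_1}^{-1})(T_{d_2}T_{c_2}^{-1})(T_{d_3}T_{c_3}^{-1}),$$
where the interior curves $d_i$ realise the three partitions of the boundary into pairs. Number the boundary so that $d_3$ separates $c_0,c_1$ from $c_2,c_3$.

Each of the triples $(d_1,c_1,c_0)$ and $(c_2,d_2,c_3)$ consists of disjoint curves with connected complement in $\Phi$. So some mapping class $\phi$ takes the first triple to the second.

The pair $d_3,c_3$ also has connected complement. Hence there is a chain of curves $\gamma_1,\dots,\gamma_{2h}$ with $\gamma_1=d_3$ and $\gamma_3=c_3$. Put $\delta=T_{\gamma_1}\cdots T_{\gamma_{2h}}$. The braid relations show that $\delta(\gamma_i)=\gamma_{i+1}$ for $i<2h$, and that $\delta^{2h+1}$ fixes each $\gamma_i$ up to isotopy. The lantern relation becomes
$$T_{c_0}=[\,T_{d_1}T_{c_1}^{-1},\ \phi\,]\ [\,T_{d_3},\ \delta^2\,].$$

Send $a,b,c,d$ to these four entries, and any other generators of $F$ to the identity. This defines a $\Phi$-bundle over $\Sigma$ minus a disc. It extends to a Lefschetz fibration $M_h\to\Sigma$ with one critical point, whose vanishing cycle is the nonseparating curve $c_0$. We have
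$$\chi(M_h)=(2h-2)|\chi(\Sigma)|+1.$$

The monodromy orbit of $c_0$ contains $\phi(c_0)=\gamma_3$. It then contains the whole chain, since $(\delta^2)^{h+1}(\gamma_i)=\gamma_{i+1}$. All curves in this orbit are null-homotopic in $M_h$, and the chain normally generates $\pi_1\Phi$. The exact sequence $\pi_1\Phi\to\pi_1M_h\to G\to1$ therefore gives $\pi_1M_h=G$.

Let $V=H_1(\Phi;\mathbb Q)$, with the monodromy action. The space $(z-1)V$ is the line spanned by $[c_0]$, and it generates $V$. Also $V\cong V^*$. So $V$ is admissible.

### There is no $S^2\times S^2$ summand

Suppose $M_h\simeq N\#(S^2\times S^2)$. Then there is a surjection of $\mathbb QG$-modules
$$\lambda:H_2(\widetilde M_h;\mathbb Q)\to\mathbb QG.$$
The universal cover is a Lefschetz fibration over $\mathbb H$. Let $Y$ be its part over $U$. We use rational coefficients.

The map $H_2(Y)\to H_2(\widetilde M_h)$ is onto. Indeed, each singular fibre is irreducible, so by duality the map to $H_2(\widetilde M_h,Y)$ records the intersection numbers with the singular fibres. These vanish, since every fibre is homologous to one that misses any given compact cycle.

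Since $U$ is homotopy equivalent to a graph, there is an exact sequence
$$0\to\mathbb Q[\Phi]\to H_2(Y)\to H_1(U;L)\to0.$$
The class $[\Phi]$ is $G$-invariant, so $\lambda$ kills it. Thus $\lambda$ induces a surjection $H_1(U;L)\to\mathbb QG$.

A class carried by a small punctured disc lifts to a 2-cycle lying over that disc. The second homology of the preimage of the full disc is spanned by $[\Phi]$. Hence $\lambda$ kills peripheral classes and induces a surjection $P_V\to\mathbb QG$. This contradicts Theorem 4.1.

### The $M_h$ lie in finitely many stable classes

First, their signatures are bounded independently of $h$. By Meyer [Me], the signature of a surface bundle over a pair of pants, with homological monodromies $A,B$ about two cuffs, is up to sign the signature of the form
$$\bigl((v,w),(v',w')\bigr)\mapsto(v+w)\cdot(1-B)w'$$
on $\{(v,w):(A^{-1}-1)v+(B-1)w=0\}$. Its absolute value is thus at most $\operatorname{rank}(B-1)$.

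Cut $\Sigma$ minus a disc into pairs of pants along the first generator of each handle, the boundaries of the handles, and the curves representing initial products of the commutators in $z$. The monodromy about each cuff is a product of at most four Dehn twists or their inverses. Each pair of pants therefore contributes at most $4$ in absolute value. The neighbourhood of the singular fibre contributes $0$. Novikov additivity gives the bound.

Second, only finitely many stable classes have fundamental group $G$ and a given signature. By Kreck [Kr], two closed oriented smooth 4-manifolds with the same normal 1-type $\xi$ and bordant normal 1-smoothings in $\Omega_4(\xi)$ become diffeomorphic after taking connected sums with suitable numbers of copies of $S^2\times S^2$. There is one normal 1-type with non-spin universal cover. The others are indexed by elements of the finite group $H^2(G;\mathbb Z/2)$.

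The group $\Omega_4(\xi)$ is computed by a spectral sequence with $E^2_{p,q}=H_p(G;\Omega_q^{SO})$ in the first case and $H_p(G;\Omega_q^{\mathrm{Spin}})$ in the others [Te]. In total degree four, all terms are finite except $E^2_{0,4}=\mathbb Z$, on which the signature is injective. So the signature $\Omega_4(\xi)\to\mathbb Z$ has finite kernel, as required.

It follows that infinitely many $M_h$ lie in one stable class. Let $M_0$ be one of them. Any other member $M$ of larger Euler characteristic satisfies part 1 of Theorem B with
$$l=\tfrac12\bigl(\chi(M)-\chi(M_0)\bigr),$$
and these values of $l$ are unbounded. Part 2 was proved above. ∎

## References

* [Ar] V. A. Artamonov, *Projective nonfree modules over group rings of solvable groups*, Mat. Sb. 116 (1981).
* [Av] G. Avramidi, *Division in group rings of surface groups*, J. London Math. Soc. 106 (2022); arXiv:2101.00682.
* [AD] G. Avramidi and T. Delzant, *Group rings and hyperbolic geometry*, arXiv:2309.16791.
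* [Ba] H. Bass, *Projective modules over free groups are free*, J. Algebra 1 (1964).
* [BW] Yu. Berest and G. Wilson, *Automorphisms and ideals of the Weyl algebra*, Math. Ann. 318 (2000).
* [Be] G. M. Bergman, *On monoids, 2-firs, and semifirs*, Semigroup Forum 89 (2014).
* [Bi] S. Bigelow, *Braid groups are linear*, J. Amer. Math. Soc. 14 (2001).
* [Bo] B. H. Bowditch, *A variation on the unique product property*, J. London Math. Soc. 62 (2000).
* [De] T. Delzant, *Sur l'anneau d'un groupe hyperbolique*, C. R. Acad. Sci. Paris 324 (1997).
* [FM] B. Farb and D. Margalit, *A Primer on Mapping Class Groups*, Princeton Univ. Press, 2012.
* [HK] I. Hambleton and M. Kreck, *Cancellation of hyperbolic forms and topological four-manifolds*, J. Reine Angew. Math. 443 (1993).
* [HL] F. Henneke and D. López-Álvarez, *Pseudo-Sylvester domains and skew Laurent polynomials over firs*, arXiv:2006.08454.
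* [HN] T. Hofmann and J. Nicholson, *Second homotopy modules and infinite homotopy stable classes of four-manifolds*, arXiv:2611.31642.
* [KO] M. Korkmaz and B. Ozbagci, *Minimal number of singular fibers in a Lefschetz fibration*, Proc. Amer. Math. Soc. 129 (2001).
* [Kr] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).
* [KS] M. Kreck and J. A. Schafer, *Classification and stable classification of manifolds: some examples*, Comment. Math. Helv. 59 (1984).
* [Ma] W. H. Mannan, *A fake Klein bottle with bubble*, arXiv:2308.11067.
* [Me] W. Meyer, *Die Signatur von Flächenbündeln*, Math. Ann. 201 (1973).
* [Ni] J. Nicholson, *Stably free modules and the unstable classification of 2-complexes*, arXiv:2108.02220.
* [Sw] R. G. Swan, *Projective modules over Laurent polynomial rings*, Trans. Amer. Math. Soc. 237 (1978).
* [Te] P. Teichner, *On the signature of four-manifolds with universal covering spin*, Math. Ann. 295 (1993).
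* [Wa] C. T. C. Wall, *Finiteness conditions for CW-complexes*, Ann. of Math. 81 (1965).
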